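\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\OPT}{{\rm OPT}}
\newcommand{\MST}{{\rm MST}}
\newcommand{\val}{{\rm val}}
\newcommand{\req}{{\rm req}}
\newcommand{\dep}{{\rm dep}}

\begin{document}
\title{On Average Depth and an Approximation Scheme for Minimum-Weight $k$-Connected Spanning Subgraphs of Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for the minimum-weight {\sl $k$-edge-connected} and {\sl $k$-vertex-connected} spanning subgraph problems in planar graphs, for every fixed $k$. The weights are arbitrary nonnegative numbers, and no edge may be duplicated. Such schemes were known for unit weights and for $2$-edge-connectivity. Our scheme also handles non-uniform requirements, including arbitrary pairwise edge-connectivity requirements in $\{1,\dots,k\}$.

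The main tool is a counterpart, for cuts, of the tradeoff between lightness $1+\rho$ and average distortion $O(1/\rho)$ due to Bartal, Filtser and Neiman. Given any feasible solution, we buy additional edges worth an $O(\rho)$ fraction of its weight. These split the problem into independent instances, in which the given solution has {\sl average depth} $O(k/\rho)$ even after the unknown optimum is drawn on top of it. A dynamic program then optimizes over all shallow solutions. Unlike the standard framework, the algorithm needs no light subgraph containing a near-optimal solution.
\end{abstract}

\section{Introduction}

A basic task in network design is to find the lightest spanning subgraph that stays connected after any $k-1$ failures. For edge failures this is the $k$-edge-connected spanning subgraph problem ($k$-ECSS), and for vertex failures it is the $k$-vertex-connected spanning subgraph problem ($k$-VCSS). When $k=1$, both ask for a minimum spanning tree (MST). When $k=2$, both contain the Hamiltonian cycle problem, so they are NP-hard even in unweighted planar graphs \cite{GJT76}. The natural goal in planar graphs is therefore a polynomial-time approximation scheme (PTAS).

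This goal has been reached for unit weights, most recently for all $k$ by Neuwohner, Traub and Zenklusen \cite{NTZ25}. For general weights, Berger, Czumaj, Grigni and Zhao \cite{BCGZ05} gave quasi-polynomial schemes for $k=2$, and Berger and Grigni \cite{BG07} gave a PTAS for $2$-ECSS. To the best of our knowledge, the existence of a PTAS has remained open for weighted $2$-VCSS, and for both weighted problems with any $k\ge3$.

The usual framework for weighted planar graphs \cite{Kle08} first passes to a light spanner, and then buys and contracts a few cycles. Both steps are problematic here. A distance spanner need not contain any feasible solution, as a cycle with one very heavy edge shows. Moreover, a cycle supplies only two disjoint paths, so buying it does not allow us to treat it as a single vertex.

In this paper we give a PTAS for weighted planar $k$-ECSS and $k$-VCSS for every fixed $k$. It is deterministic and runs in time $c(k,\epsilon)\cdot n^{O(k/\epsilon^2)}$, for some function $c$ (Theorem~\ref{thm:main}). A simple planar graph has a vertex of degree at most $5$, so for simple graphs this covers every $k$.

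\subsection{Lightness vs.\ Average Depth}

Our decomposition parallels the spanning tree of Bartal, Filtser and Neiman \cite{BFN19}, which has weight $(1+\rho)w(\MST)$ and average distortion $O(1/\rho)$. We adapt one idea from that work, its reweighting step: if everything added to the MST is priced at $1/\rho$ times its weight, then a construction of constant lightness adds only an $O(\rho)$ fraction, and its guarantee degrades by only $1/\rho$. Like theirs, our guarantee holds on average, and is independent of $n$.

Our setting has cuts in place of distances. The MST is replaced by an arbitrary feasible solution $T$. Distortion is replaced by {\em depth}, which is roughly the number of nested cycles that separate an edge of $T$ from a root. We buy a family of nested cycles whenever its price, inflated by $1/\rho$, is less than the weight of $T$ that it encloses. This costs $O(\rho)w(T)$ in total. Afterwards, for {\em every} edge set $F$ with $w(F)\le w(T)$, the average depth of $T$ in $T\cup F$ is $O(k/\rho)$, where depth is measured within the resulting instances (Theorem~\ref{thm:decomp}). In particular this holds for the optimum, which the algorithm does not know.

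\subsection{An Almost Minimum $k$-Connected Spanning Subgraph}

The scheme applies beyond uniform requirements. Suppose that each vertex has a requirement $r(v)\in\{0,\dots,k\}$, and each pair needs $\min\{r(u),r(v)\}$ edge-disjoint or internally vertex-disjoint paths. We find a solution of weight at most $(1+\epsilon)\OPT+\epsilon\cdot w(\MST)$, which is a PTAS when all requirements are positive. For edge-connectivity we also obtain a PTAS for arbitrary pairwise requirements $r(u,v)\in\{1,\dots,k\}$ (Theorem~\ref{thm:pairwise}). Zero weights are allowed, so these results include the augmentation of an existing network, provided that it is planar together with the candidate edges. We do not obtain a PTAS for the Steiner case, where requirements may be zero and the MST may be much heavier than the optimum.

\paragraph{Outline and Techniques.}
A violated cut can be drawn as a closed curve that meets the solution fewer than $k$ times, so it cannot cross $k$ nested cycles of the solution. We use this twice. First, once we buy $2k$ nested cycles and the edges of $T$ between them, the inside and the outside become independent instances. Second, within each instance we may follow the optimum near the root and switch to $T$ at large depth. The bound on the average depth makes this switch cheap. After the deep part of $T$ is contracted, the resulting solution $F'$ is such that $T\cup F'$ has bounded treewidth.

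The graph itself may still have large treewidth, and a decomposition of $T\cup F'$ depends on $F'$. However, if the edges are listed along a walk around a spanning tree of $T$, then every part of a suitable decomposition consists of a bounded number of intervals. A dynamic program can try all such parts (Theorem~\ref{thm:dp}).

\subsection{Related Work}

In general graphs, weighted $k$-ECSS has a $2$-approximation \cite{KV94}, and so does the problem with pairwise edge-connectivity requirements \cite{Jai01}. For unweighted planar graphs, schemes for $k=2$ and $k=3$ appear in \cite{CGSZ04} and \cite{Zhe17}. The paper \cite{NTZ25} also gives a PTAS for raising the edge-connectivity of a planar network from a constant $k$ to $k+1$. If edges may be bought several times, weighted planar schemes for vertex requirements up to $2$ and $3$ are given in \cite{BK08} and \cite{BZ16}. That is a different problem, since copies of a single cycle provide any desired edge-connectivity.

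Several ingredients below have precedents. Cutting planar graphs along layers goes back to \cite{Bak94,Kle08}; for decompositions suited to higher connectivity see \cite{Zhe17,NTZ25}. Cycles that are cheap relative to the weight they enclose were used for bisection in \cite{FKM15}, and separating cycles were charged to an approximate solution in \cite{CCKMM16}. Dynamic programming over a few intervals of a known solution, justified by the treewidth of its union with the optimum, is an idea of Klein and Marx \cite{KM14}.

\section{Preliminaries}

Fix an integer $k\ge1$. The graph $G=(V,E)$ is connected, loopless and embedded in the sphere. It may have parallel edges, and it has nonnegative rational edge weights $w$. Let $n=|V|+|E|$. Running times suppress a polynomial in the bit length of the weights. We identify a spanning subgraph with its edge set, and ignore the trivial graph with one vertex.

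\paragraph{Instances and Cuts.}
An {\em instance} $I$ consists of $G$, $w$, symmetric requirements $r(u,v)\in\{0,\dots,k\}$, and a set $U\subseteq V$ of {\em fragile} vertices. A set $F\subseteq E$ is {\em feasible} if every pair $u\ne v$ is joined in $F$ by $r(u,v)$ paths, no two of which share an edge or a fragile inner vertex. We assume that $E$ is feasible, and write $\OPT(I)$ for the minimum weight of a feasible set. A {\em backbone} is a feasible connected spanning subgraph.

The instance has {\em vertex requirements} if $r(u,v)=\min\{r(u),r(v)\}$ for a given $r:V\to\{0,\dots,k\}$. Thus $k$-ECSS is the case $r\equiv k$, $U=\emptyset$. After keeping only the lightest edge of each parallel class, $k$-VCSS is the case $r\equiv k$, $U=V$.

A {\em cut} is a labeling $x:V\to\{0,1,*\}$ in which only fragile vertices receive $*$. It {\em separates} $u,v$ if $\{x(u),x(v)\}=\{0,1\}$. Let $\delta(x)$ be the set of edges whose ends are separated. Let $\req(x)$ be the largest requirement of a separated pair (throughout, $\max\emptyset=0$), and let
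\[
\val_F(x)=|x^{-1}(*)|+|F\cap\delta(x)|~.
\]
The cut is {\em violated} in $F$ if $\val_F(x)<\req(x)$. By Menger's theorem, $F$ is feasible if and only if no cut is violated.

\paragraph{Contraction.}
For $B\subseteq E$, the instance $I/B$ is obtained by contracting each component of $(V,B)$, called a {\em class}, and deleting loops. The requirement between two classes is the largest requirement between their members. A class is fragile if and only if it consists of a single fragile vertex. Contraction preserves the properties of having vertex requirements, of having positive requirements, and of having $U=\emptyset$.

The cuts of $I/B$ correspond to those cuts of $I$ in which every edge of $B$ has both ends labeled $0$ or both ends labeled $1$. This correspondence preserves $\delta$, $\val$ and $\req$. Write $F/B$ for the edges of $F$ that survive in $I/B$. It follows that if $F$ is feasible (or a backbone) in $I$, then so is $F/B$ in $I/B$.

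\paragraph{Heights.}
Two faces are {\em adjacent} if they share a vertex. For a set $A$ of faces, $\bar A$ is its complement and $E(A)$ is the set of edges incident to a face of $A$. A {\em height function} $\phi$ assigns integers to the faces so that adjacent faces differ by at most $1$. Let $\partial\phi$ be the set of edges whose two sides have different heights. We write, for example, $\{\phi>i\}$ for the set of faces of height above $i$.

The {\em elements} of a cut $x$ are the edges of $\delta(x)$ and the vertices labeled $*$. The cut {\em touches} the faces incident to its elements. It is {\em connected} if the bipartite incidence graph between its elements and the faces it touches is connected. The next lemma is a form of the standard duality between minimal cuts and cycles.

\begin{lemma}\label{lem:connected}
If $F$ is not feasible, then some connected cut is violated in $F$.
\end{lemma}
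\begin{proof}
Take a cut that separates $u,v$ and has value less than $r(u,v)$. Let $\Sigma$ be a minimal subset of its elements whose removal disconnects $u$ from $v$ in $G$. Let $C_u,C_v$ be the components of $u,v$ in $G-\Sigma$. Label the vertices of $\Sigma$ by $*$, those of $C_u$ by $0$, and the rest by $1$. By minimality, the elements of this cut are exactly $\Sigma$. In particular it is violated.

Suppose it is not connected. Then $\Sigma$ splits into nonempty sets $\Sigma_1,\Sigma_2$ such that no face is incident to both. Subdivide the edges of $\Sigma$, so that all elements become vertices. By minimality, each element has a neighbor in $C_u$ and a neighbor in $C_v$. Let $E_1$ be the set of edges between $C_u$ and $\Sigma_1$. The boundary walk of a face uses edges leaving $C_u$ an even number of times, and either all or none of these edges are in $E_1$. Face boundaries generate the cycle space, so every cycle has an even number of edges in $E_1$. But a cycle passing through $C_u$, one element of $\Sigma_1$, $C_v$, and one element of $\Sigma_2$ has exactly one such edge, a contradiction.
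\end{proof}

\begin{lemma}\label{lem:confine}
Let $\phi$ be a height function and $a$ an integer. Suppose that $F$ contains every edge of $\partial\phi$ whose two sides have heights in $[a,a+k]$. Then a connected cut $x$ with $\val_F(x)<k$ cannot touch both $\{\phi\le a\}$ and $\{\phi\ge a+k\}$.
\end{lemma}
\begin{proof}
Suppose it does. By connectivity, for each $a\le i<a+k$ some element is incident to both $\{\phi\le i\}$ and $\{\phi>i\}$. The faces at an element are pairwise adjacent, so their heights are exactly $i$ and $i+1$. Hence these $k$ elements are distinct. Each is a vertex labeled $*$ or an edge of $F$, and so $\val_F(x)\ge k$.
\end{proof}

\paragraph{Treewidth.}
A {\em corner} of an embedded graph is a half-edge together with the next half-edge clockwise around the same vertex. An edge set {\em splits} a corner if it contains the edge of exactly one of these two half-edges. We use the following known results.

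\begin{lemma}[\cite{RS84}]\label{lem:radius}
A planar graph of radius $d$ has treewidth at most $3d+1$.
\end{lemma}

\begin{lemma}[\cite{RS91,ST94}]\label{lem:carving}
Let $J$ be a connected graph embedded in the sphere, with at least one edge and treewidth at most $b$. There is a rooted binary tree whose leaves are the edges of $J$, such that the set of leaves below any node splits at most $2(b+1)$ corners of $J$.
\end{lemma}

Lemma~\ref{lem:carving} is trivial for one edge. Otherwise it combines two facts: the branchwidth of $J$ is at most $b+1$ \cite{RS91}, and the carving width of the medial graph of $J$ is twice the branchwidth of $J$ \cite{ST94}. The vertices and edges of the medial graph are the edges and corners of $J$.

\section{Light Decomposition with Constant Average Depth}

In this section an instance comes with a backbone $T$ and an arbitrary root vertex $o$. Both are inherited under contraction. The {\em mass} $m(f)$ of a face $f$ is the weight of the edges of $T$ incident to it. For every set $A$ of faces,
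\begin{equation}\label{eq:mass}
w(T\cap E(A))\le m(A)\le 2w(T\cap E(A))~.
\end{equation}

\begin{definition}[Depth]
Let $J\subseteq E$. A step between two adjacent faces costs $0$ if they share an edge outside $J$, and costs $1$ otherwise. The {\em depth} $\dep_J(f)$ is the least cost of a walk to $f$ from a face incident to $o$.
\end{definition}

Note that $\dep_J$ is a height function with $\partial\dep_J\subseteq J$, and that $\dep_{J'}\le\dep_J$ whenever $J'\subseteq J$.

\begin{theorem}[Light Decomposition]\label{thm:decomp}
Let $I$ be an instance with backbone $T$, and let $0<\rho<1$. In polynomial time one can find a set $Z\subseteq E$ and contractions $I_1,\dots,I_s$ of $I$, with pairwise disjoint edge sets and inherited backbones $T_1,\dots,T_s$, such that:
\begin{enumerate}
\item $w(Z)\le2\rho\cdot w(T)$.
\item If $S_j$ is feasible in $I_j$ for every $j$, then $Z\cup\bigcup_jS_j$ is feasible in $I$.
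\item In each $I_j$, every edge set $J$ satisfies
\begin{equation}\label{eq:avg}
\sum_f m(f)\cdot\dep_J(f)\le\frac{2k}{\rho}\cdot\big(w(J)+4w(T_j)\big)~.
\end{equation}
\end{enumerate}
\end{theorem}

The edges of $Z$ are bought in groups of the following form.

\begin{definition}[Moat]
A {\em moat} is a height function $\phi$ with values in $\{0,\dots,2k\}$ that vanishes on the faces incident to $o$. Its edge set and its price are
\[
Z(\phi)=\partial\phi\cup\big(T\cap E(\{0<\phi<2k\})\big)~,\qquad p(\phi)=w(\partial\phi)+m(\{0<\phi<2k\})~.
\]
The moat is {\em cheap} if $p(\phi)/\rho<m(\{\phi=2k\})$. A {\em core} of $\phi$ is a set of faces $A\supseteq\{\phi=2k\}$ such that any adjacent $f\in A$ and $g\notin A$ have $\phi(f)=k+1$ and $\phi(g)=k$.
\end{definition}

By \eqref{eq:mass}, $w(Z(\phi))\le p(\phi)$. The factor $1/\rho$ in the definition of a cheap moat plays the role of the reweighting of \cite{BFN19}. The theorem rests on two lemmas.

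\begin{lemma}\label{lem:split}
Let $A$ be a core of a moat $\phi$. The instances $I_{\rm in}=I/E(\bar A)$ and $I_{\rm out}=I/E(A)$ have disjoint edge sets. If $S_{\rm in}$ and $S_{\rm out}$ are feasible in them, then $S_{\rm in}\cup S_{\rm out}\cup Z(\phi)$ is feasible in $I$.
\end{lemma}

\begin{lemma}\label{lem:innermost}
In polynomial time one can either determine that $I$ has no cheap moat, or find a cheap moat and a core of it such that $I_{\rm in}$ has no cheap moat.
\end{lemma}

We derive the theorem first, and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
While the current instance has a cheap moat, take $\phi$ and $A$ from Lemma~\ref{lem:innermost}. Add $Z(\phi)$ to $Z$, output $I_{\rm in}$, and continue with $I_{\rm out}$. At the end, output the current instance. A core of a cheap moat is nonempty, so every iteration removes an edge. Disjointness and the second property follow from Lemma~\ref{lem:split} by induction.

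If $T'$ is the current backbone, then an iteration pays
\[
w(Z(\phi))\le p(\phi)<\rho\cdot m(A)\le2\rho\cdot w(T'\cap E(A))~.
\]
The edges of $E(A)$ are absent from $I_{\rm out}$, so each edge of $T$ is charged at most once. This gives the first property.

For the third, recall that $I_j$ has no cheap moat. For each integer $i\ge0$ consider the moat
\[
\phi_i=\min\{2k,\max\{0,\dep_J-i\}\}~.
\]
It satisfies $\rho\cdot m(\{\phi_i=2k\})\le p(\phi_i)$. Only edges of $J$ can lie in $\partial\phi_i$, and each does so for at most $2k$ values of $i$. A face $f$ has $0<\phi_i(f)<2k$ for at most $2k$ values of $i$, and has $\phi_i(f)=2k$ for at least $\dep_J(f)-2k$ values. Let $M\le2w(T_j)$ be the total mass. Summing over $i$,
\[
\rho\sum_fm(f)\big(\dep_J(f)-2k\big)\le2k\cdot w(J)+2kM~.
\]
Since $\rho<1$, this implies \eqref{eq:avg}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:split}}

Every edge lies in $E(A)\cup E(\bar A)$, so no edge survives in both instances. Suppose that $S=S_{\rm in}\cup S_{\rm out}\cup Z(\phi)$ is not feasible. By Lemma~\ref{lem:connected} there is a connected cut $x$ with $\val_S(x)<\req(x)\le k$.

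If $x$ touches only faces of $A$, then no edge of $E(\bar A)$ lies in $\delta(x)$ or has an end labeled $*$. Hence $x$ is a cut of $I_{\rm in}$, and it is violated in $S_{\rm in}$, a contradiction. The case where $x$ touches only faces of $\bar A$ is symmetric.

Otherwise, by connectivity, some element of $x$ is incident to both $A$ and $\bar A$. Thus $x$ touches a face of height $k$. Since $\partial\phi\subseteq S$, Lemma~\ref{lem:confine} with $a=0$ and with $a=k$ shows that $x$ touches only faces of $\{0<\phi<2k\}$. Consequently $T\cap\delta(x)\subseteq Z(\phi)$, and $\val_S(x)\ge\val_T(x)\ge\req(x)$, again a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:innermost}}

We first show how to minimize $p(\phi)/\rho-m(\{\phi=2k\})$ over all moats, using a standard encoding of heights (see, e.g., \cite{Ish03}). For $1\le i\le2k$, let the binary variable $y_{f,i}$ indicate that $\phi(f)\ge i$. Moats correspond to the assignments that vanish on the faces at $o$ and satisfy $y_{f,i+1}\le y_{g,i}$ whenever $f,g$ are equal or adjacent. Writing $f_e,g_e$ for the two sides of an edge $e$, the objective is
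\[
\frac1\rho\sum_{e}\sum_{i=1}^{2k}w(e)\,|y_{f_e,i}-y_{g_e,i}|+\sum_fm(f)\Big(\frac{y_{f,1}-y_{f,2k}}{\rho}-y_{f,2k}\Big)~.
\]
Up to an additive constant, this is a minimum source--sink cut problem with one node per variable. The constraints are arcs of infinite capacity, each absolute value is a pair of opposite arcs, and each linear term is an arc from the source or to the sink. A cheap moat exists exactly when the minimum of the objective is negative.

Given a cheap moat $\phi$, let $A(\phi)$ be the set of faces that {\em cannot} be reached from a face at $o$ by a walk through adjacent faces of height at most $k$. This is a core. The edges of $E(\overline{A(\phi)})$ form a connected subgraph, whose vertex set $K$ contains $o$. Thus $I_{\rm in}$ is obtained by contracting the single set $K$ into the root. If $I_{\rm in}$ has no cheap moat, we are done.

Otherwise let $\phi'$ be a cheap moat of $I_{\rm in}$. The faces of $I_{\rm in}$ that avoid its root are exactly the faces of $G$ that avoid $K$, and they have the same boundaries and masses in both graphs. Keep $\phi'$ on these faces, and set it to $0$ on all other faces of $G$. Around each vertex outside $K$ the heights are the same in both graphs, and around each vertex of $K$ they are all $0$. Hence we obtain a cheap moat of $I$.

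This moat vanishes on $\overline{A(\phi)}$ and on every face adjacent to it. At least one such face lies in $A(\phi)$, so $A(\phi')\subsetneq A(\phi)$. Replace $\phi$ by $\phi'$ and repeat. The number of repetitions is at most the number of faces. \qed

\section{Solutions of Small Treewidth Relative to a Tree}\label{sec:dp}

Here we show how to compete with any solution whose union with a known spanning tree has small treewidth.

\begin{theorem}\label{thm:dp}
Suppose we are given an instance with vertex requirements, a spanning tree $T_0$ and an integer $b\ge1$. If $F$ is a feasible set such that $T_0\cup F$ has treewidth at most $b$, then, without knowing $F$, one can find a feasible set of weight at most $w(F)$ in time $c'(k,b)\cdot n^{O(b)}$, for some function $c'$.
\end{theorem}

We begin by ordering the graph. For a half-edge $d$, let $\bar d$ be the other half of its edge, and let $\sigma(d)$ be the next half-edge clockwise around its vertex. The walk around $T_0$ moves from $d$ to $\sigma(\bar d)$ if $d$ belongs to $T_0$, and to $\sigma(d)$ otherwise. It visits all the half-edges in one cycle, which we start at an arbitrary place. Order the edges by their first half-edge, and the vertices by their first half-edge belonging to $T_0$.

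\begin{definition}[Piece]
A {\em piece} is a triple $(P,X,Y)$, where $P\subseteq E$ is a union of at most $b+2$ intervals, $X\subseteq V$ has size at most $b+1$, and $Y\subseteq V\setminus X$ is a union of at most $2b+3$ intervals. We require that no edge of $T_0$ joins $Y$ to $V\setminus(X\cup Y)$. A {\em partial solution} for the piece is a set $S\subseteq P$ with all its ends in $X\cup Y$. A {\em context} is a set $R\subseteq E\setminus P$ with no end in $Y$.
\end{definition}

There are $n^{O(b)}$ pieces. We state the dynamic program in a general form, as it is needed again in Section~\ref{sec:pairwise}.

\begin{lemma}\label{lem:dp}
Let some of the feasible sets be designated {\em good}. Suppose that for each piece, every partial solution has a {\em signature}, which is computable in time $t$ and takes one of at most $N$ values. Assume the following {\em exchange property}: if $S,S'$ have the same signature, $R$ is a context and $S\cup R$ is good, then $S'\cup R$ is good. If $F$ is good and $T_0\cup F$ has treewidth at most $b$, then a feasible set of weight at most $w(F)$ can be found in time $t\cdot N^{O(1)}n^{O(b)}$.
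\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
Let every feasible set be good, and fix a piece. A {\em local cut} is the restriction of a cut to $X\cup Y$. Its value in a partial solution $S$ is the number of vertices of $Y$ labeled $*$ plus the number of edges of $S$ whose ends it separates.

For each labeling $\xi$ of $X$ and all $a_0,a_1\in\{0,\dots,k\}$, consider the local cuts $x$ that extend $\xi$ and satisfy
\[
\max\{r(y):y\in Y,\ x(y)=i\}\ge a_i\qquad\mbox{for }i=0,1~.
\]
The signature of $S$ records their minimum value, or $k$ if none has value below $k$. Each entry is computed by trying all witnesses for the two inequalities and solving a minimum cut problem. The number of signatures depends only on $k$ and $b$.

To verify the exchange property, suppose that $x$ is violated in $S'\cup R$. Let $\xi$ be its restriction to $X$, and let $a_0,a_1$ be the two maxima above. The local value of $x$ in $S'$ is less than $k$. So some local cut meets the same conditions and has no larger value in $S$. Relabel $Y$ according to it. Since $R$ has no end in $Y$, the new cut has value at most $\val_{S'\cup R}(x)$ in $S\cup R$. Its requirement is no smaller, because $\req(x)=\min_{i\in\{0,1\}}\max\{r(v):x(v)=i\}$. Thus $S\cup R$ is not feasible. The theorem now follows from Lemma~\ref{lem:dp}.
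\end{proof}

\subsection{Proof of Lemma~\ref{lem:dp}}

Process the pieces by increasing $|P|$. The {\em candidates} for $(P,X,Y)$ are its partial solutions of two kinds: those with at most one edge, and unions of two sets stored for pieces whose edge sets partition $P$ into two nonempty parts. Store a lightest candidate of each signature. Finally, return the lightest feasible set stored for $(E,\emptyset,V)$. The running time is as claimed.

For the analysis, apply Lemma~\ref{lem:carving} to $J=T_0\cup F$, and identify each node of the binary tree with the set $Q\subseteq J$ of leaves below it. Let $X_Q$ be the set of vertices incident to both $Q$ and $J\setminus Q$, and let $Y_Q$ be the set of the other vertices incident to $Q$. Partition $E$ into intervals that each contain exactly one edge of $J$. Let $P_Q$ be the union of the intervals that contain an edge of $Q$.

We claim that $(P_Q,X_Q,Y_Q)$ is a piece. Omitting the half-edges outside $J$ from the walk around $T_0$ gives the walk around $T_0$ in the graph $J$. The steps of this walk correspond bijectively to the corners of $J$, and a step enters or leaves $Q$ exactly when $Q$ splits its corner. So the half-edges of $Q$ form at most $b+2$ intervals among those of $J$. Hence $P_Q$ consists of at most $b+2$ intervals, and so does the set $W$ of vertices whose first half-edge in $T_0$ belongs to $Q$. Each vertex of $X_Q$ has at least two split corners, so $|X_Q|\le b+1$. Therefore $Y_Q=W\setminus X_Q$ consists of at most $2b+3$ intervals. Every edge of $T_0$ with an end in $Y_Q$ lies in $Q$, which proves the claim.

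Now visit the nodes from the leaves up, modifying a good set $F^*$ that initially equals $F$. Call a node {\em active} until its parent has been visited; the root is always active. We maintain two invariants for each active node $Q$. First, $F^*\cap P_Q$ is a partial solution and $F^*\setminus P_Q$ is a context for the piece of $Q$. Second, if $Q$ has been visited, then $F^*\cap P_Q$ is stored for that piece. Both hold initially, since $F\subseteq J$.

When $Q$ is visited, the set $F^*\cap P_Q$ is a candidate. Indeed, at a leaf it still equals $F\cap P_Q$, which has at most one edge. At any other node it is the union of two sets stored for the children. Replace it by the stored set of the same signature. Then $F^*$ remains good, and its weight does not increase.

The new edges lie in $P_Q$ and have their ends in $X_Q\cup Y_Q$. Any other active node $Q'$ either contains $Q$ or is disjoint from it. In the first case $P_Q\subseteq P_{Q'}$ and $X_Q\cup Y_Q\subseteq X_{Q'}\cup Y_{Q'}$. In the second, $P_Q$ avoids $P_{Q'}$ and $X_Q\cup Y_Q$ avoids $Y_{Q'}$. So the invariants persist. After the root is visited, $F^*$ is a feasible set stored for $(E,\emptyset,V)$, and $w(F^*)\le w(F)$. \qed

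\section{The Approximation Scheme}

We now combine the previous two sections to obtain the main result.

\begin{theorem}\label{thm:main}
For every $k\ge1$ and $0<\epsilon<1$, given a planar instance with vertex requirements, one can find a feasible set of weight at most $(1+\epsilon)\OPT+\epsilon\cdot w(\MST)$ in time $c(k,\epsilon)\cdot n^{O(k/\epsilon^2)}$. If all requirements are positive, its weight is at most $(1+\epsilon)\OPT$. In particular, weighted $k$-ECSS and $k$-VCSS admit a PTAS in planar graphs.
\end{theorem}

Set
\[
\rho=\epsilon/20~,\qquad D=\lceil12k/\rho^2\rceil~,\qquad b=12(D+k)+16~.
\]
The following lemma converts small average depth into small treewidth.

\begin{lemma}\label{lem:shallow}
Let $I$ be one of the instances output by Theorem~\ref{thm:decomp}, and let $T$ be its backbone. Define $A=\{\dep_T>D+k\}$ and $T_{\rm deep}=T\cap E(\{\dep_T\ge D\})$. Then:
\begin{enumerate}
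\item $w(T_{\rm deep})\le\rho\cdot w(T)$, and if $S$ is feasible in $I/E(A)$, then $S\cup T_{\rm deep}$ is feasible in $I$.
\item $I/E(A)$ has a feasible set of weight at most $\OPT(I)+\rho\cdot w(T)$ whose union with $T/E(A)$ has treewidth at most $b$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe one round of improvement. Given a backbone $T$, apply Theorem~\ref{thm:decomp}. In each $I_j$, form the contraction of Lemma~\ref{lem:shallow}, run Theorem~\ref{thm:dp} with any spanning tree of the contracted backbone, and add $T_{\rm deep}$ to the result. This gives a feasible set for $I_j$ of weight at most $\OPT(I_j)+2\rho\cdot w(T_j)$. Let $S$ be the union of these sets and $Z$, which is feasible in $I$.

The $I_j$ are contractions of $I$ with disjoint edge sets. Hence $\sum_j\OPT(I_j)\le\OPT$ and $\sum_jw(T_j)\le w(T)$, so $w(S)\le\OPT+4\rho\cdot w(T)$. We will use only the weaker bound
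\begin{equation}\label{eq:round}
w(S)\le\OPT+5\rho\cdot w(T)=\OPT+\frac\epsilon4\cdot w(T)~.
\end{equation}

To start, add edges in order of weight until they form a feasible set $S_0$. Every added edge weighs at most $\OPT$, so $w(S_0)\le n\cdot\OPT$. Obtain $S_{i+1}$ by running a round with the backbone $S_i\cup\MST$. For $\ell=1+\lceil\log_2n\rceil$, inequality \eqref{eq:round} gives
\[
w(S_\ell)\le\frac{\OPT+\frac\epsilon4w(\MST)}{1-\epsilon/4}+\Big(\frac\epsilon4\Big)^{\ell}n\cdot\OPT\le\Big(1+\frac{7\epsilon}{12}\Big)\OPT+\frac\epsilon3\cdot w(\MST)~.
\]
If all requirements are positive then $w(\MST)\le\OPT$, and the last expression is at most $(1+\epsilon)\OPT$. The running time follows from $b=O(k/\epsilon^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:shallow}}

Let $F$ be an optimal solution of $I$, and let $J=T\cup F$. Since $T$ is feasible, $w(J)\le2w(T)$. By \eqref{eq:mass}, \eqref{eq:avg} and Markov's inequality,
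\begin{equation}\label{eq:deep}
w\big(T\cap E(\{\dep_J\ge D\})\big)\le m(\{\dep_J\ge D\})\le\frac{12k}{\rho D}\cdot w(T)\le\rho\cdot w(T)~.
\end{equation}
As $\dep_T\le\dep_J$, this also bounds $w(T_{\rm deep})$. The set $A$ is a core of the moat $\psi=\min\{2k,\max\{0,\dep_T-D\}\}$. Both $Z(\psi)$ and the feasible set $T/E(\bar A)$ of the inner instance are contained in $T_{\rm deep}$. So the first assertion follows from Lemma~\ref{lem:split}.

\paragraph{Switching from the optimum to the backbone.}
Define
\[
F'=\big(F\cap E(\{\dep_J\le D+k\})\big)\ \cup\ \big(T\cap E(\{\dep_J\ge D\})\big)~.
\]
By \eqref{eq:deep}, $w(F')\le\OPT(I)+\rho\cdot w(T)$. Since $\partial\dep_J\subseteq T\cup F$, the set $F'$ contains every edge of $\partial\dep_J$ whose sides have depths in $[D,D+k]$.

Suppose that a connected cut $x$ is violated in $F'$. By Lemma~\ref{lem:confine}, either all the faces it touches have $\dep_J<D+k$, or all of them have $\dep_J>D$. In the first case $F\cap\delta(x)\subseteq F'$, and in the second $T\cap\delta(x)\subseteq F'$. Then $x$ is violated in $F$ or in $T$, which is impossible. By Lemma~\ref{lem:connected}, $F'$ is feasible in $I$, and so $F'/E(A)$ is feasible in $I/E(A)$.

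\paragraph{Bounding the treewidth.}
Let $J'=T\cup F'$. We claim that
\begin{equation}\label{eq:depth}
\dep_{J'}(f)\le2(D+k)+1\qquad\mbox{for every }f\notin A~.
\end{equation}
Take a walk that realizes $\dep_T(f)\le D+k$, and let $g$ be its last face with $\dep_J(g)\le D+k$. Since $J'\subseteq J$, we have $\dep_{J'}(g)\le D+k$. The step leaving $g$, if any, costs at most $1$. Each later step is between two faces with $\dep_J>D+k$. Such faces share no edge of $F'\setminus T$, so the step costs the same for $J'$ as for $T$. This proves \eqref{eq:depth}.

Form a planar graph $H$ from $J'$ by placing a new node in each face of $J'$ and joining it to all the vertices of that face. Each face of $G$ lies in a face of $J'$. A step of cost $0$ for $J'$ stays in the same face of $J'$. A step of cost $1$ passes through a vertex of the spanning subgraph $J'$, so it moves a distance of at most $2$ in $H$. By \eqref{eq:depth}, every vertex incident to a face of $\bar A$ is within distance $4(D+k)+4$ of $o$ in $H$.

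Next we check that every class of $I/E(A)$ is connected in $T$. The function $\dep_T$ is constant inside each face of $T$, so $A$ is made up of whole faces of $T$. Since $T$ is spanning and connected, both ends of any edge of $E(A)$ lie on the boundary of one such face, and this boundary is a connected subgraph of $T\cap E(A)$.

Moreover, every class has a vertex incident to a face of $\bar A$. Otherwise no edge could leave the class, so it would contain $o$, whose faces all lie in $\bar A$.

Contracting the classes in $H$ therefore yields a planar graph of radius at most $4(D+k)+5$ that contains $J'/E(A)$. By Lemma~\ref{lem:radius}, its treewidth is at most $12(D+k)+16=b$. \qed

\section{Arbitrary Pairwise Requirements}\label{sec:pairwise}

The only place where we used vertex requirements is the signature in the proof of Theorem~\ref{thm:dp}. For edge-connectivity we can remove this assumption, at the cost of a larger exponent.

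\begin{theorem}\label{thm:pairwise}
For every fixed $k$, there is a PTAS for planar instances with $U=\emptyset$ and arbitrary requirements $r(u,v)\in\{1,\dots,k\}$.
\end{theorem}

A signature must now remember which vertices lie on each side of a small cut. We make this possible by ensuring that small cuts have short descriptions. Let $q=\lceil1/\rho\rceil$ and $L=3k^2q$. Given a spanning tree $T_0$, call a feasible set $F$ {\em good} if every cut $x$ with $\val_F(x)<k$ has $|T_0\cap\delta(x)|\le L$. The next two lemmas concern instances as in the theorem.

\begin{lemma}\label{lem:tame}
Every feasible set $F$ can be made good by adding edges of $T_0$ of total weight at most $\rho\cdot w(T_0)$.
\end{lemma}
\begin{proof}
Requirements are positive, so $F$ contains a spanning tree $F_0$. The edges outside $F_0$ form a spanning tree of the dual graph, which we root arbitrarily. The {\em level} of $e\in T_0\setminus F_0$ is the number of edges of $T_0$ on the path from this root up to and including $e$. Group these edges by their level modulo $q$, and add the lightest group to $F$.

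Let $x$ have value less than $k$ in the enlarged set. The set $\delta(x)$ is an edge-disjoint union of dual cycles, each containing an edge of $F_0$. Removing the fewer than $k$ edges of $F_0\cap\delta(x)$ leaves fewer than $k$ paths in the dual tree. Each path consists of at most two parts that lead away from the root. Along such a part the levels are consecutive and fewer than $k$ edges were added, so it has fewer than $kq$ edges of $T_0$. Altogether $|T_0\cap\delta(x)|\le k+2k^2q\le L$.
\end{proof}

\begin{lemma}\label{lem:pairsig}
For fixed $k,b,L$, the good sets have a signature with the exchange property that takes polynomially many values and is computable in polynomial time.
\end{lemma}
\begin{proof}
Fix a piece $(P,X,Y)$ and a partial solution $S$. If $Y\ne V$ and some component of $(X\cup Y,S)$ lies inside $Y$, then $S\cup R$ is disconnected for every context $R$. All such $S$ receive one special signature, for which the exchange property is vacuous. For any other $S$ there are at most $b+1$ components, so the local cuts of value less than $k$ can be listed in polynomial time.

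Call an edge of $T_0$ {\em inner} if it has an end in $Y$; both its ends then lie in $X\cup Y$. For $\xi:X\to\{0,1\}$ and $0\le a<k$, let ${\cal C}_S(\xi,a)$ be the set of local cuts that extend $\xi$ and have value at most $a$ in $S$. If this set is empty, the signature records ``empty''. If some member separates the ends of more than $L$ inner edges, it records ``large''. Otherwise it records four items:
\begin{itemize}
\item $\tau$, the largest number of inner edges whose ends are separated by one member;
\item $\alpha$, the largest requirement of a pair in $X\cup Y$ separated by some member;
\item $\beta$, the largest $r(y,z)$ such that $z\notin X\cup Y$ and two members disagree on $y\in Y$;
\item $x^*$, the lexicographically first member.
\end{itemize}
Since $T_0$ is a spanning tree, $x^*$ is determined by $\xi$ and by the at most $L$ inner edges it cuts, up to swapping the two labels when $X=\emptyset$. So there are $n^{O(kL2^b)}$ signatures.

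Suppose that $S,S'$ have the same signature and $S\cup R$ is good. Let $x$ be a cut with $\val_{S'\cup R}(x)<k$; other cuts need no checking. Let $\xi$ be its restriction to $X$, and let $a=|S'\cap\delta(x)|$. Then ${\cal C}_{S'}(\xi,a)$ is nonempty, and hence so is ${\cal C}={\cal C}_S(\xi,a)$. Call a cut {\em glued} if it agrees with a member of ${\cal C}$ on $X\cup Y$ and with $x$ elsewhere. Every glued cut has value at most $\val_{S'\cup R}(x)$ in $S\cup R$.

As $S\cup R$ is good, every glued cut contains at most $L$ edges of $T_0$. So the record is not ``large'', and $\tau$ plus the number of non-inner edges in $T_0\cap\delta(x)$ is at most $L$. Thus $|T_0\cap\delta(x)|\le L$.

It remains to show that $x$ is not violated. For each pair $u,v$ separated by $x$, it suffices to find a glued cut of requirement at least $r(u,v)$. If $u,v\notin Y$, any glued cut will do. If $u,v\in X\cup Y$, then $\alpha\ge r(u,v)$, and we use a member of ${\cal C}$ attaining $\alpha$. Otherwise we may assume $u\in Y$ and $v\notin X\cup Y$. If $x^*(u)=x(u)$, use $x^*$. If not, two members of ${\cal C}_{S'}(\xi,a)$ disagree on $u$, so $\beta\ge r(u,v)$. Take $y,z$ attaining $\beta$ for $S$, and use a member of ${\cal C}$ that labels $y$ by $1-x(z)$.
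\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairwise}]
Run the algorithm of Theorem~\ref{thm:main}, replacing Theorem~\ref{thm:dp} by Lemma~\ref{lem:dp} with the signature of Lemma~\ref{lem:pairsig}. In each contracted instance, apply Lemma~\ref{lem:tame} to the solution given by Lemma~\ref{lem:shallow}. It becomes good at an extra cost of at most $\rho\cdot w(T_j)$, and its union with $T_0$ does not change. A round therefore returns a feasible set of weight at most $\OPT+5\rho\cdot w(T)$. This is \eqref{eq:round}, and the rest of the proof is unchanged.
\end{proof}

\end{document}
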